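\documentclass[11pt]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[square]{natbib}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[proposition]{Assumption}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\cc}{\mathsf c}
\newcommand{\dd}{\mathsf d}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\title[Einstein relation for crystal growth]{Einstein relation for the growth of a rough crystal surface}
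\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Above the roughening temperature, a crystal is predicted to grow at a speed proportional to the supersaturation, the constant being the Green--Kubo mobility of the equilibrium surface. We prove this Einstein relation, and the strict positivity of the mobility, for the discrete Gaussian model on $\Z^2$ at high temperature. For the solid-on-solid model we prove the Wilson--Frenkel growth law, uniformly in the supersaturation, up to a factor that tends to one as the temperature tends to infinity.
\end{abstract}

\maketitle

\section{Introduction}\label{sec.intro}

A crystal in contact with a supersaturated vapor grows, and the dependence of its speed on the supersaturation $\lambda$ reflects the structure of its surface. A smooth surface has to nucleate every new layer, and is expected to move more slowly than any power of $\lambda$. \citet*{BCF} introduced the \emph{roughening transition} as the temperature at which this obstacle disappears. A rough surface should move at a speed proportional to $\lambda$, and the \emph{Einstein relation} identifies the constant with an equilibrium quantity, the Green--Kubo \emph{mobility} of \citet{Spohn}. These predictions concern an infinite surface, observed for an infinite time before $\lambda$ is sent to zero; the response of a finite surface is linear at every temperature. At high temperature, we prove both predictions for the discrete Gaussian model (Theorem~\ref{t.einstein}) and linear growth for the solid-on-solid model (Theorem~\ref{t.WF}).

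\subsection{Setting}

A surface is a function $h\colon\Z^2\to\Z$, with formal energy $\mathcal H(h)=\sum_{x\sim y}V(h_x-h_y)$, summed over edges. The inverse temperature is included in $V$. Adding an atom at $x$ turns $h$ into $h+\one_x$ and changes the energy by
\[
w_x(h)\coloneqq\sum_{y:\,y\sim x}\bigl(V(h_x+1-h_y)-V(h_x-h_y)\bigr)\,.
\]
Given a rate function $\cc$, the Glauber dynamics in the field $\lambda\ge0$ makes the jumps
\begin{equation}\label{eq.rates}
h\to h+\one_x\ \text{ at rate }\ \cc(w_x(h)-\lambda),\qquad
h+\one_x\to h\ \text{ at rate }\ e^{w_x(h)-\lambda}\cc(w_x(h)-\lambda)\,.
\end{equation}
We start from $h(0)\equiv0$. Under Assumption~\ref{a.model} below, the speed
\[
v(\lambda)\coloneqq\lim_{s\to\infty}h_0(s)/s
\]
exists almost surely and is deterministic (Lemma~\ref{lem.speed}).

Let $\nu$ be the ergodic gradient Gibbs measure of slope zero (see Subsection~\ref{ss.GK}). Let $\mathcal P_s$ be the semigroup at $\lambda=0$, let $\cc_x\coloneqq\cc(w_x)$, and let $\dd_x$ be the upward rate minus the downward rate at $x$ when $\lambda=0$. The mobility is
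\begin{equation}\label{eq.GK}
\mu\coloneqq\E_\nu[\cc_0]-\int_0^\infty\sum_{x\in\Z^2}\E_\nu[\dd_0\,\mathcal P_s\dd_x]\,ds\,.
\end{equation}

\subsection{Main results}

Write $V''(k)\coloneqq V(k+1)-2V(k)+V(k-1)$.

\begin{assumption}\label{a.model}
The functions $V\colon\Z\to\R$ and $\cc\colon\R\to(0,\infty)$ satisfy:
\begin{enumerate}
\item[(A1)] (\emph{Convex potential.}) $V$ is even and $0\le V''\le\beta$.
\item[(A2)] (\emph{Monotone rates.}) $\cc(w)$ is nonincreasing, $e^w\cc(w)$ is nondecreasing, and both are bounded.
\end{enumerate}
\end{assumption}

The main examples are the discrete Gaussian model, $V(k)=\beta k^2/2$, and the solid-on-solid model, $V(k)=\beta|k|/2$. The rates $\min(1,e^{-w})$ and $1/(1+e^w)$ satisfy (A2).

\begin{theorem}\label{t.einstein}
There is a universal $\beta_0>0$ such that, under Assumption~\ref{a.model} with $\beta\le\beta_0$ and $\inf V''>0$,
\[
\mu>0\qquad\text{and}\qquad\lim_{\lambda\downarrow0}\frac{v(\lambda)}{\lambda}=\mu\,.
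\]
\end{theorem}

The second result needs no uniform convexity. Set $b(w)\coloneqq w/(e^w-1)$, with $b(0)\coloneqq1$.

\begin{theorem}\label{t.WF}
For every $\eps>0$ there is $\beta_0(\eps)>0$ with the following property. Suppose that Assumption~\ref{a.model} holds with $\beta\le\beta_0(\eps)$, and that $w_*\coloneqq4\sup_k|V(k+1)-V(k)|$ is finite. Then, for every $\lambda>0$,
\[
(1-\eps)\min_{|w|\le w_*}\frac{\cc(w-\lambda)}{b(w)}\le\frac{v(\lambda)}{1-e^{-\lambda}}\le(1+\eps)\max_{|w|\le w_*}\frac{\cc(w-\lambda)}{b(w)}\,.
\]
\end{theorem}

In particular, $v(\lambda)\asymp\lambda$ as $\lambda\downarrow0$. The classical model of crystal growth \citep{WG} is the solid-on-solid model with $\cc(w)=\min(1,e^{2\beta-w})$, in which atoms land at rate one and evaporate at rate $e^{w-\lambda}$. For it, Theorem~\ref{t.WF} gives the \emph{Wilson--Frenkel law} in the form
\[
\lim_{\beta\downarrow0}\ \sup_{\lambda>0}\Bigl|\frac{v(\lambda)}{1-e^{-\lambda}}-1\Bigr|=0\,.
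\]

Linear growth is expected in the whole rough phase, and our $\beta_0$ is not the roughening point. For the solid-on-solid model we do not prove that $v(\lambda)/\lambda$ converges.

\subsection{Proof strategy}

In time $s$ the field should lift the surface by about $\lambda s$, while a rough surface has logarithmic width. The field therefore takes over shortly after the critical time $\lambda^{-1}$. We compute the response at time $T=\lambda^{-3/2}$, on tori of side comparable to $\sqrt T$, and then pass to infinite time by comparison. Throughout, the surface is tied to a profile $a$ by springs of strength $t$, which gives a Gibbs measure $\pi_{t,a}$.

\subsubsection{The susceptibility}
If the heights were real, raising $a$ by a constant would raise the mean of $\pi_{t,a}$ by the same constant. For integer heights there is a periodic error. We show that at high temperature it is $O(t^2)$, uniformly in $a$ (Proposition~\ref{pro.susc}).

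\subsubsection{Exact barriers}
From this we construct jump rates that carry $\pi_{t,a}$ exactly to $\pi_{t,a+s}$ and are pointwise close to $b(w_x)$ (Proposition~\ref{pro.flow}). They give growing surfaces whose law is known at all times and which can be ordered with the driven dynamics. This proves Theorem~\ref{t.WF}, and it also gives $\mu>0$.

\subsubsection{The sharp constant}
We move the springs at speed $\mu\lambda$ and use a corrector to show that the relative entropy of the driven surface stays $o((\lambda T)^2)$. An interpolation inequality converts this to a bound $o(\lambda T)$ in the supremum norm (Proposition~\ref{pro.block}). Finally, these small systems serve as local sub- and supersolutions for the infinite one.

\subsection{Background}

\citet{CW} and \citet{NG} predicted, by nonrigorous renormalization, that the mobility is positive in the rough phase and zero in the smooth phase. \citet{Spohn} derived Green--Kubo formulas for interface mobilities, and \citet{Schonmann} proved the Einstein relation for solid-on-solid interfaces of fixed finite size. For Langevin dynamics of real heights \citep{FuS}, a constant field merely translates the solution. \citet{Toninelli} surveys discrete two-dimensional interface dynamics, including special growth models whose stationary measures are explicit. No such description is available for \eqref{eq.rates}.

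In equilibrium, roughness at high temperature is due to \citet{FrS}. Convergence of the discrete Gaussian model to the free field was proved at high temperature by \citet*{BPR}, and a recent preprint \citep{OpenAI} treats the whole rough phase. \citet{BB} found the order of the spectral gap for the hierarchical version of the model. To our knowledge, neither a linear lower bound on $v(\lambda)$ nor the positivity of $\mu$ was previously known for the two models considered here, at any temperature.

For one particle in a random environment, the Einstein relation was proved by \citet*{GMP}, and with a rate by \citet{BX}. As in those papers, we separate a response estimate at a finite, $\lambda$-dependent scale from a passage to infinite time that is uniform in $\lambda$. Their regeneration times have no counterpart for an infinite surface.

Several of our tools come from elsewhere. We use the stochastic localization of \citet{Eldan}, which is equivalent to the Polchinski flow; see \citet*{BBD}. Controlling this flow by the susceptibility, through correlation inequalities, is an idea of \citet{BD}. The closest relative of the induction in Proposition~\ref{pro.susc} is the work of \citet{Radu} on the short-distance behavior of the sine-Gordon model, which also removes period averages and interpolates between two bounds on a derivative. Section~\ref{sec.response} follows the entropy method of \citet{Yau}, with correctors in the manner of \citet{KV} and \citet{Varadhan}. Monotone comparison with slowly moving equilibrium surfaces was used by \citet*{CMT}.

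\subsection{Outline of the paper}

Section~\ref{sec.prelim} constructs the speed and introduces the pinned measures. Section~\ref{sec.susc} proves the susceptibility bound and builds the barriers. Section~\ref{sec.stiff} contains the estimates that use uniform convexity, and Section~\ref{sec.response} computes the response at time $T$. Both theorems are proved in Section~\ref{sec.proofs}.

\section{Notation and preliminaries}\label{sec.prelim}

\subsection{Notation}

The letter $\Lambda$ denotes a square two-dimensional discrete torus of side at least $3$, with graph distance $|x-y|$, Laplacian $\Delta$, adjacency matrix $\mathsf N$ and translations $\tau_x$. On $\R^\Lambda$ we use the Euclidean norm $|\cdot|$, the operator norm $\|\cdot\|$ and the gradient $\nabla$. The constant vector is $\one$, and $a+s$ means $a+s\one$. For functions on $\Z^\Lambda$ we set $D_xF(h)\coloneqq F(h+\one_x)-F(h)$. All such functions are assumed to grow at most exponentially.

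By (A2), $\log\cc$ is $1$-Lipschitz and $\cc(w)\asymp\min(1,e^{-w})$. We will use that $b(-w)=e^wb(w)=b(w)+w$, that $b$ is decreasing with $b''$ bounded, that $b$ and $\log b$ are $1$-Lipschitz, and that
\begin{equation}\label{eq.b}
\min(1,e^{-w})\le b(w)\le(1+|w|)\min(1,e^{-w})\,.
\end{equation}

\subsection{The graphical construction and the speed}

Give every site an up-clock and a down-clock. These are Poisson processes whose rate bounds all the rates \eqref{eq.rates}, and uniform marks decide which rings are accepted. This coupling has the following \emph{comparison property}. Two ordered surfaces $h\le h'$ stay ordered as long as, at each site, the field acting on $h$ is at most the field acting on $h'$. Indeed, if $h_x=h'_x$, then $w_x(h)\ge w_x(h')$ by convexity, and (A2) orders the rates. Extra downward jumps of $h$ and extra upward jumps of $h'$ are harmless. The dynamics also commutes with the addition of an integer.

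\begin{lemma}[Existence of the speed]\label{lem.speed}
There are numbers $v(\lambda)$ and a constant $C$, independent of $\lambda$, such that for $s\ge2$, on $\Z^2$ and on every torus of side at least $s^2$,
\[
\P\bigl(|h_0(s)-v(\lambda)s|>Cs^{3/5}\bigr)\le Cs^{-10}\,.
\]
\end{lemma}

\begin{proof}
Outside an event of probability $e^{-s}$, the height $h_0(s)$ is determined by the clocks within distance $Cs$. Its law and its mean $\alpha(s)$ thus depend on the choice of graph only through exponentially small errors. Take the torus of side $\lceil s^2\rceil$ and cut time into unit intervals. Condition on the event, of probability $1-O(s^{-20})$, that no site has more than $\log^2s$ rings in any interval. The intervals remain independent. By comparison, changing one of them changes $h_0(s)$ by at most $2\log^2s$. McDiarmid's inequality gives $\P(|h_0(s)-\alpha(s)|>s^{3/5})\le Cs^{-10}$.

A union bound on the torus of side $\lceil4s^2\rceil$, followed by comparison with flat surfaces at time $s$, gives $\alpha(s+s')=\alpha(s)+\alpha(s')+O(s^{3/5})$ for $s'\le s$. Hence $\lim_k2^{-k}\alpha(2^ks)$ exists and is within $Cs^{3/5}$ of $\alpha(s)$. This limit is additive and locally bounded in $s$, so it is linear.
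\end{proof}

Almost sure convergence of $h_0(s)/s$ follows by Borel--Cantelli.

\subsection{Pinned measures and localization}

For $t>0$ and $a\in\R^\Lambda$, define a probability measure on $\Z^\Lambda$ by
\[
\pi_{t,a}(h)\coloneqq Z_t(a)^{-1}\exp\bigl(-\mathcal H(h)-\tfrac t2|h-a|^2\bigr)\,.
\]
Then $\pi_{t,a}(h+\one_x)=e^{-w_x^{t,a}(h)}\pi_{t,a}(h)$, where
\[
w_x^{t,a}\coloneqq w_x+\sigma_x,\qquad\sigma_x\coloneqq t\bigl(h_x-a_x+\tfrac12\bigr)\,.
\]
The \emph{pinned dynamics} with field $\theta$ and centers $a$ is \eqref{eq.rates} with $\lambda$ replaced by $\theta-\sigma_x$. At $\theta=0$ it is reversible for $\pi_{t,a}$.

Let $M_t(a)$ and $K_t(a)$ be the mean and the covariance matrix of $\pi_{t,a}$, and set
\[
P_t\coloneqq tK_t=\nabla M_t,\qquad\zeta_t\coloneqq P_t\one-\one,\qquad\bar\zeta(t)\coloneqq\sup_a\|\zeta_t(a)\|_\infty\,.
\]
The entries of $P_t$ are nonnegative, by the FKG inequality. Since $M_t(a+1)=M_t(a)+1$ and $V$ is even,
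\begin{equation}\label{eq.period}
M_t(0)=0,\qquad\|M_t(a+s)-M_t(a)-s\|_\infty\le1\,.
\end{equation}
The same facts give $\E\exp(\pm t\langle\one,h-M_t\rangle)\le e^{t|\Lambda|}$. So, for fixed $\Lambda$, the matrix $K_t$ is bounded uniformly in $a$ and locally uniformly in $t$. Exponential tilts only change $a$, so the higher cumulants are bounded too. This justifies the differentiations below.

Sample $h$ from $\pi_{t,a}$, let $B$ be an independent Brownian motion in $\R^\Lambda$, and put
\begin{equation}\label{eq.loc}
a(r)\coloneqq r^{-1}\bigl(ta+(r-t)h+B(r-t)\bigr),\qquad r\ge t\,.
\end{equation}
By Bayes' formula, the law of $h$ given this process up to time $r$ is $\pi_{r,a(r)}$. The process is therefore Markov, and for a Brownian motion $W$,
\begin{equation}\label{eq.sde}
da=(M_r-a)\frac{dr}r+\frac{dW}r,\qquad dM_r=K_r\,dW,\qquad dK_r=-K_r^2\,dr+d(\text{martingale})\,,
\end{equation}
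where $M_r$ and $K_r$ are evaluated at $a(r)$. Write $T_{t,r}U(a)\coloneqq\E[U(a(r))]$. Completing the square shows that $a(r)$ has density proportional to
\begin{equation}\label{eq.density}
Z_r(a')\exp\bigl(-\tfrac\kappa2|a'-a|^2\bigr),\qquad\kappa\coloneqq\frac{tr}{r-t}\,.
\end{equation}
Differentiating \eqref{eq.density} and \eqref{eq.sde} in $a$ gives two formulas for the gradient:
\begin{equation}\label{eq.grad}
\nabla T_{t,r}U=\kappa\Cov\bigl(U(a(r)),a(r)\bigr)=\E\bigl[J_{t,r}^{\top}\nabla U(a(r))\bigr]\,,
\end{equation}
where $r\partial_rJ_{t,r}=(P_r-I)J_{t,r}$ and $J_{t,t}=I$. Since $P_r$ is symmetric with nonnegative entries,
\begin{equation}\label{eq.J}
J_{t,r}\text{ has nonnegative entries, and its row and column sums lie in }[e^{-\eta},e^\eta]\,,
\end{equation}
with $\eta=\int_t^r\bar\zeta(r')\,dr'/r'$. In particular $\|J_{t,r}\|\le e^\eta$. The martingale $T_{r',r}U(a(r'))$ has differential $\nabla T_{r',r}U\cdot dW/r'$. It\^o's formula, \eqref{eq.grad} and Cauchy--Schwarz therefore give
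\begin{equation}\label{eq.LSI}
\Var U(a(r))\le\frac{e^{2\eta}}t\,\E|\nabla U(a(r))|^2,\qquad\Ent U^2(a(r))\le\frac{2e^{2\eta}}t\,\E|\nabla U(a(r))|^2\,.
\end{equation}

\section{Susceptibility estimates}\label{sec.susc}

This section shows that $\bar\zeta(t)$ decays as $t\downarrow0$, and deduces that the pinned measures can be lifted by jumps with controlled rates. We fix a small $\delta>0$ and assume
\[
t_0\coloneqq\delta^2,\qquad\beta\le\delta^3\,.
\]
In this section, constants are universal unless stated otherwise. In particular, they do not depend on $\delta$, $\Lambda$ or $a$.

\subsection{The initial scale}

At strength $t_0$ the springs dominate the interaction, while each height is still spread over many integers.

\begin{lemma}\label{lem.base}
Let $\vartheta\coloneqq\inf V''/(2t_0)$. The following hold under $\pi_{t_0,a}$.
\begin{enumerate}
\item[\rm(i)] There are functions $k_{xy}(h,a)$ such that $t_0\Cov(F,h_y)=\sum_x\E[k_{xy}D_xF]$ for all $F$, and
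\[
(1-C\delta)(I+\vartheta\mathsf N)(x,y)\le k_{xy}/b(w_x^{t_0,a})\le(1+C\delta)(I-2\delta\mathsf N)^{-1}(x,y)\,.
\]
\item[\rm(ii)] $\sum_y|(P_{t_0}-I)(x,y)|e^{2|x-y|}\le C\delta$, and $P_{t_0}(x,y)\ge\vartheta/2$ if $x\sim y$.
\item[\rm(iii)] $\Var F\le C(\delta)\sum_x\E[\min(1,e^{-w_x^{t_0,a}})(D_xF)^2]$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1.} We treat one site. Let $p$ be a probability on $\Z$ with $p(n+1)=e^{-w(n)}p(n)$ and $t_0\le Dw\le t_0+4\beta$. The conditional law of $h_x$ given the other heights has this form. Summation by parts gives
\[
\Cov_p(F,g)=\E_p[k^gDF],\qquad k^g(n)\coloneqq\frac1{p(n)}\sum_{n'>n}\bigl(g(n')-\E_pg\bigr)p(n')\,,
\]
and $k^g\ge0$ if $g$ is nondecreasing. For $g_0(n)\coloneqq b(-w(n-1))-b(w(n))$ the sum telescopes, and $k^{g_0}=b(w)$. Since $-b'(w)-b'(-w)=1$, we have $Dg_0=(1+O(\delta))t_0$. Comparing $g$ with multiples of $g_0$ shows that
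\begin{equation}\label{eq.stein}
0\le\alpha_-\le Dg\le\alpha_+\quad\Longrightarrow\quad(1-C\delta)\alpha_-b(w)\le t_0k^g\le(1+C\delta)\alpha_+b(w)\,.
\end{equation}
Next, $\E_pe^{-w(n)}=\E_pe^{w(n-1)}=1$ and $Dw\le2t_0$, so
\begin{equation}\label{eq.w2}
\E_p[w^2]\le\E_p[e^w+e^{-w}-2]\le e^{2t_0}-1\le3\delta^2\,.
\end{equation}
This uses only the upper bound on $Dw$, so it holds under every $\pi_{t,a}$ with $t\le t_0$. It gives $\E_pb(w)=1+O(\delta)$, and so the variance of $p$ is $(1+O(\delta))/t_0$.

\emph{Step 2.} We run a Dobrushin-type argument. Let $m_y$ be the conditional mean of $h_y$. Raising a neighbor by one tilts the conditional law by $e^g$, where $\inf V''\le Dg\le\beta$. The intermediate tilts $e^{\theta g}$ are covered by Step~1, so $m_y$ increases by an amount in $[\vartheta,2\delta]$. Let $S_s$ be the heat-bath semigroup, which resamples each height at rate one and preserves monotone functions. Since $\partial_sS_sh_y=S_s(m_y-h_y)$, the matrix $u_{xy}(s)\coloneqq D_xS_sh_y$ satisfies, entrywise,
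\[
u(0)=I,\qquad u(\vartheta\mathsf N-I)\le\partial_su\le u(2\delta\mathsf N-I)\,.
\]
Hence $\int_0^\infty u\,ds$ lies between $I+\vartheta\mathsf N$ and $(I-2\delta\mathsf N)^{-1}$. With $\Cov_x$ the covariance given the heights away from $x$,
\[
\Cov(F,h_y)=\int_0^\infty\sum_x\E\Cov_x(F,S_sh_y)\,ds\,.
\]
Now \eqref{eq.stein} gives (i). Taking $F=h_x$ gives $P_{t_0}(x,y)=\E k_{xy}$, and (ii) follows.

\emph{Step 3.} If all $|D_xF|\le1$, then $\sum_yh_y\pm F$ are nondecreasing, so $|D_xS_sF|\le e^{-(1-8\delta)s}$. Such functions span a dense subspace, so $S_s$ has spectral gap at least $1/2$. That is, $\Var F\le2\sum_x\E\Var_xF$. In the setting of Step~1, if $p(n+1)\le p(n)$, then $p(n+1+i)\le p(n+1)e^{-t_0i^2/2}$ for $i\ge0$. The symmetric bound holds on the other side of the mode. Thus one of the two tails at the edge $\{n,n+1\}$ has mass at most $C(\delta)\min(p(n),p(n+1))$. Cheeger's inequality on $\Z$ gives (iii).
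\end{proof}

\subsection{Decay of the periodic error}

\begin{proposition}[Susceptibility bound]\label{pro.susc}
There are universal $\delta_0,\gamma_0>0$ such that, for $\delta\le\delta_0$ and $t\le t_0$,
\begin{equation}\label{eq.susc}
\bar\zeta(t)\le C\delta(t/t_0)^2\,.
\end{equation}
Moreover, with $\gamma_t\coloneqq\gamma_0\sqrt{t/t_0}$, for every $a$ and every $\varphi\colon\Lambda\to\R$ with $\Lip\varphi\le\gamma_t$,
\begin{equation}\label{eq.CT}
\|e^\varphi P_t(a)e^{-\varphi}\|\le C\,.
\end{equation}
\end{proposition}

\begin{proof}
Suppose that $\int_{t_*}^{t_0}\bar\zeta(r)\,dr/r\le1$. We prove both bounds for $t\in[t_*,t_0]$. They make this integral at most $C\delta<1$, so by continuity it never reaches $1$, and the proposition follows. The case $t=t_0$ is Lemma~\ref{lem.base}(ii).

\emph{Step 1.} We prove \eqref{eq.CT}. Let $\varrho$ be the law \eqref{eq.density} of $a(t_0)$. Its potential has Hessian $\mathsf H=\kappa I+t_0(I-P_{t_0})$, which is bounded and has nonpositive off-diagonal entries. Let $\mathcal A\ge0$ be the operator on $L^2(\varrho)$ with quadratic form $\E|\nabla U|^2$. Its spectral gap is at least $t/e^2$ by \eqref{eq.LSI}, and at least $\kappa-C\delta t_0$ by the Bakry--\'Emery criterion. Since $\kappa\le2t$ for $t\le t_0/2$ and $\kappa\ge t_0$ otherwise, the gap is at least $g\coloneqq\kappa/(2e^2)$.

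Consider $\mathbf L\coloneqq\mathcal A+\mathsf H$ on $L^2(\varrho;\R^\Lambda)$. The identity $\nabla e^{-s\mathcal A}=e^{-s\mathbf L}\nabla$ gives the formula of \citet{HS},
\[
\Cov_\varrho(U,U')=\E\langle\nabla U,\mathbf L^{-1}\nabla U'\rangle\,.
\]
The semigroup $e^{-s\mathbf L}$ preserves positivity, because of the signs in $\mathsf H$. For a bounded vector field $f$ we thus have, componentwise,
\[
|e^{-s\mathbf L}f|\le\|f\|_\infty\,e^{-s\mathbf L}\one=\|f\|_\infty\nabla e^{-s\mathcal A}\langle\one,\cdot\rangle\,.
\]
The right side has $L^2$ norm at most $\|f\|_\infty|\Lambda|^{1/2}e^{-gs}$. Bounded fields are dense, so $\mathbf L\ge g$ by the spectral theorem.

We now conjugate, as in \citet{CT}. The symmetric part of $e^\varphi\mathbf Le^{-\varphi}$ is $\mathbf L$ minus the matrix $t_0P_{t_0}(x,y)(\cosh(\varphi_x-\varphi_y)-1)$. By Lemma~\ref{lem.base}(ii), this matrix has norm at most $C\gamma_0^2t\le g/2$, if $\gamma_0$ is small. Hence $\|e^\varphi\mathbf L^{-1}e^{-\varphi}\|\le C/\kappa$. Since $M_t=T_{t,t_0}M_{t_0}$, formula \eqref{eq.grad} gives
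\[
\langle f,P_tf'\rangle=\kappa\,\E\langle P_{t_0}f,\mathbf L^{-1}f'\rangle\qquad(f,f'\in\R^\Lambda)\,,
\]
and \eqref{eq.CT} follows.

\emph{Step 2.} We prove a contraction estimate. Fix $y\in\Lambda$ and set
\[
[U]_\gamma\coloneqq\sup_a\bigl|e^{\gamma|\cdot-y|}\nabla U(a)\bigr|\,.
\]
For $U$ with $U(a+1)=U(a)$, put $\Pi U(a)\coloneqq U(a)-\int_0^1U(a+s)\,ds$. Then $[\Pi U]_\gamma\le2[U]_\gamma$. Let $t_*\le t\le t_0/4$, so that $\gamma_{4t}/2=\gamma_t$, and suppose that $U=\Pi U$. By \eqref{eq.grad}, \eqref{eq.CT} and Gr\"onwall's inequality,
\begin{equation}\label{eq.local}
[T_{t,4t}U]_{\gamma_t}\le C[U]_{\gamma_t}\,.
\end{equation}
On the other hand, $U$ vanishes somewhere on each segment $a+[0,1]$. By Cauchy--Schwarz, and because $\Lambda$ is two-dimensional,
\[
\sup|U|\le\sup|\langle\one,\nabla U\rangle|\le C\gamma_t^{-1}[U]_{\gamma_t}\,.
\]
The covariance matrix of $a(4t)$ has norm at most $C/t$, by \eqref{eq.loc} and \eqref{eq.CT}. The first formula in \eqref{eq.grad} then gives
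\[
[T_{t,4t}U]_0\le C\sqrt t\,\sup|U|\le C\delta[U]_{\gamma_t}\,.
\]
Interpolating with \eqref{eq.local} by Cauchy--Schwarz,
\begin{equation}\label{eq.contract}
[\Pi T_{t,4t}U]_{\gamma_t/2}\le C\sqrt\delta\,[U]_{\gamma_{4t}/2}\,.
\end{equation}

\emph{Step 3.} We apply this to the total force
\[
\Omega_t(a)\coloneqq-\langle\one,\nabla\log Z_t(a)\rangle=t\langle\one,a-M_t(a)\rangle\,.
\]
It satisfies $\nabla\Omega_t=-t\zeta_t$. Since $Z_t(a+1)=Z_t(a)$, we have $\Pi\Omega_t=\Omega_t$. By \eqref{eq.sde}, $\Omega_t=T_{t,r}\Omega_r$. Let $t_k\coloneqq4^{-k}t_0$, and define
\[
U_y^0\coloneqq t_0\,\Pi(a_y-M_{t_0,y}),\qquad U_y^{k+1}\coloneqq\Pi T_{t_{k+1},t_k}U_y^k\,.
\]
By induction, $\Omega_{t_k}=\sum_yU_y^k$. Lemma~\ref{lem.base}(ii) and \eqref{eq.contract} give $[U_y^k]_{\gamma_{t_k}/2}\le C\delta t_0(C\sqrt\delta)^k$ while $t_k\ge t_*$. For $t\in[t_{k+1},t_k]$ with $t\ge t_*$, we use \eqref{eq.grad} and \eqref{eq.J} and sum over $y$:
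\[
t\bar\zeta(t)\le e\sup_a\|\nabla\Omega_{t_k}\|_\infty\le C\gamma_{t_k}^{-2}\delta t_0(C\sqrt\delta)^k\,.
\]
Thus $\bar\zeta(t)\le C\delta(16C\sqrt\delta)^k\le C\delta16^{-k}$ for small $\delta$. This is \eqref{eq.susc}.
\end{proof}

\subsection{Transport and barriers}

From now on $\delta\le\delta_0$, and $m\le t_0$ denotes the strength of the springs in the pinned dynamics.

\begin{proposition}[Lifting the pinned measure]\label{pro.flow}
There are functions $j_x(h,a)$ with $|j_x/b(w_x^{m,a})-1|\le C\delta$ such that, for every $F$,
\[
\frac d{ds}\Big|_{s=0}\E_{\pi_{m,a+s}}[F]=\sum_x\E_{\pi_{m,a}}[j_xD_xF]\,.
\]
\end{proposition}

\begin{proof}
Run \eqref{eq.loc} from $(m,a)$. The function $U(a')\coloneqq\E_{\pi_{t_0,a'}}F$ has gradient $t_0\Cov_{\pi_{t_0,a'}}(F,h)$, and $\E_{\pi_{m,a}}F=T_{m,t_0}U(a)$. By \eqref{eq.grad} and Lemma~\ref{lem.base}(i), the identity holds with
\[
j_x\coloneqq\E\Bigl[\sum_y(J_{m,t_0}\one)_y\,k_{xy}(h,a(t_0))\Bigm|h\Bigr]\,.
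\]
By \eqref{eq.J} and \eqref{eq.susc}, the sum equals $(1+O(\delta))\,b(w_x^{t_0,a(t_0)})$. Finally,
\[
w_x^{t_0,a(t_0)}=w_x^{m,a}+\tfrac12(t_0-m)-B_x(t_0-m)\,,
\]
where $B$ is independent of $h$, and $\log b$ is $1$-Lipschitz.
\end{proof}

Fix a field $\theta\ge0$, a speed $u\ge0$ and a profile $g\in\R^\Lambda$. At time $s$, write $\hat w_x\coloneqq w_x^{m,g+us}$ and
\[
\Xi_x\coloneqq u\,j_x(h,g+us)-(1-e^{-\theta})\,\cc(\hat w_x-\theta)\,.
\]
The \emph{barrier} with parameters $(\theta,u,g)$ starts from $\pi_{m,g}$ and follows the pinned dynamics with field $\theta$ and centers $g+us$. In addition, it jumps from $h$ to $h+\one_x$ at rate $(\Xi_x(h))_+$, and from $h+\one_x$ to $h$ at rate $e^{\hat w_x(h)}(\Xi_x(h))_-$.

\begin{lemma}[Law of a barrier]\label{lem.barrier}
The barrier $\eta(s)$ has law $\pi_{m,g+us}$. If $K_m(a)(x,x)\le\mathsf v$ for all $a$ and $x$, then, for $S,D\ge1$,
\[
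\P\Bigl(\sup_{s\le S}\|\eta(s)-M_m(g)-us\|_\infty>D+u+2\Bigr)\le CS|\Lambda|e^{-D^2/(4\mathsf v)}\,,
\]
where $C$ depends on $\cc$ and on upper bounds for $\theta$ and $u$.
\end{lemma}

\begin{proof}
Under $\pi=\pi_{m,g+us}$, the net flux of the pinned dynamics from $h$ to $h+\one_x$ is $\pi(h)(1-e^{-\theta})\cc(\hat w_x-\theta)$. The extra jumps change it to $\pi(h)uj_x$. By Proposition~\ref{pro.flow}, the measures $\pi_{m,g+us}$ solve the forward equation, so they dominate its minimal solution. The jump rate at $x$ is at most $C(1+|\hat w_x|)$, which has bounded second moment by \eqref{eq.w2}. The expected number of jumps is thus finite. So there is no explosion, and the two solutions agree.

Let $Y_x(s)\coloneqq|\eta_x(s)-M_{m,x}(g)-us|$. The variance bound holds under all exponential tilts, so \eqref{eq.period} gives $\P(Y_x(s)>D+1)\le2e^{-D^2/(2\mathsf v)}$. If $Y_x$ ever exceeds $D+u+2$, then it exceeds $D+1$ at an integer time or just before a jump at $x$. Bound the expected number of such jumps by Cauchy--Schwarz, and sum over $x$.
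\end{proof}

\section{Stiffness estimates}\label{sec.stiff}

In this section and the next, $\delta$ is a small universal constant and $\inf V''>0$. Constants may depend on $V$ and $\cc$. We first bound the covariance by that of a massive free field. We then show that a measure with small entropy and small Dirichlet form is concentrated, in the supremum norm, near the equilibrium profile.

\begin{lemma}[Covariance bound]\label{lem.cov}
For $t\le t_0$ and every $a$, we have $K_t(a)\le C(t-\Delta)^{-1}$ as quadratic forms.
\end{lemma}

\begin{proof}
Run \eqref{eq.loc} from $(t,a)$. Let $Q_r\coloneqq\diag(P_r\one)-P_r$, so that $\langle f,Q_rf\rangle=\frac12\sum_{x,y}P_r(x,y)(f_x-f_y)^2$. By \eqref{eq.sde}, the matrix $rQ_r$ has drift $2Q_r-\diag(P_r^2\one)+P_r^2$. Expanding $P_r=\diag(P_r\one)-Q_r$ shows that the quadratic form of this drift is
\[
|Q_rf|^2-\sum_{x,y}\zeta_{r,x}P_r(x,y)(f_x-f_y)^2\le|Q_rf|^2+2\bar\zeta(r)\langle f,Q_rf\rangle\,.
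\]
Let $f_r$ solve $r\dot f_r=-Q_rf_r$ with $f_t=f$, and let $\phi(r)\coloneqq\exp(-2\int_t^r\bar\zeta(r')\,dr'/r')$. The drift of $\phi(r)\,r\langle f_r,Q_rf_r\rangle$ is then at most $-\phi(r)r^2|\dot f_r|^2$. Hence
\[
t\langle f,Q_tf\rangle\ge\E\Bigl[\phi(t_0)\,t_0\langle f_{t_0},Q_{t_0}f_{t_0}\rangle+\int_t^{t_0}\phi(r)r^2|\dot f_r|^2\,dr\Bigr]\,.
\]
By Lemma~\ref{lem.base}(ii), the first term is at least $\alpha\langle f_{t_0},-\Delta f_{t_0}\rangle$, with $\alpha\coloneqq t_0\vartheta/4$. By \eqref{eq.susc},
\[
\int_t^{t_0}\frac{dr}{\phi(r)r^2}\le\frac1t-\frac1{t_0}+\frac{C\delta}{t_0}\le\frac1t\,,
\]
so the second term is at least $t|f-f_{t_0}|^2$. Minimizing over $f_{t_0}$ gives $Q_t\ge I-t(t-\alpha\Delta)^{-1}$. Therefore $P_t\le\bar\zeta(t)I+t(t-\alpha\Delta)^{-1}$. The lemma follows, since $\bar\zeta(t)\le Ct$ and $-\Delta\le8$.
\end{proof}

\begin{lemma}[Rows of the covariance]\label{lem.rows}
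If $|\Lambda|^{-1}\le t\le t_0$, then, for every $a$ and $x$,
\[
\sum_y(1+\sqrt t\,|x-y|)^6P_t(x,y)^2\le Ct,\qquad\|M_t(a)-a\|_\infty\le1+Ct^{-1/2}\Lip a\,.
\]
\end{lemma}

\begin{proof}
We use a weighted form of the argument of \citet{Nash}. By \eqref{eq.grad}, $P_t(x,\cdot)=\E q_t$, where $q_r\coloneqq J_{r,t_0}^\top P_{t_0}(x,\cdot)$ is computed along the path $a(\cdot)$. We have $q_r\ge0$, $\langle\one,q_r\rangle\le2$ and $-r\dot q_r=(P_r-I)q_r$. Let $\omega_r(y)\coloneqq(1+\theta\gamma_r|x-y|)^3$ and $f\coloneqq\omega_rq_r$, with $\theta$ a small constant. Split $f=f'+f''$, where $f''$ is the restriction of $f$ to $\{\theta\gamma_r|x-y|\ge2\}$. Then $-r\partial_r\log\omega_r$ is nonpositive everywhere, and at most $-1$ on this set.

Apply \eqref{eq.CT} with $\varphi=(3\theta)^{-1}\log\omega_r$, and use $\cosh(3\theta z)-1\le9\theta^2\cosh z$. For small $\theta$ this gives
\[
\langle f,\omega_rP_r\omega_r^{-1}f\rangle\le\langle f,P_rf\rangle+\tfrac18|f|^2\le17\langle f',P_rf'\rangle+\tfrac98|f''|^2+\tfrac18|f|^2\,,
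\]
where we also used $0\le P_r\le1+C\delta$. Now expand $f'$ in Fourier modes and use Lemma~\ref{lem.cov}. If $C'$ is large, the modes on which $-\Delta>C'r$ contribute at most $|f'|^2/8$ to the first term. There are at most $Cr|\Lambda|$ other modes. Each contributes at most $C/|\Lambda|$, because $f'$ is bounded in $\ell^1$. Altogether,
\[
-r\partial_r|f|^2\le-\tfrac32|f|^2+Cr\,.
\]
At $r=t_0$ we have $|f|\le C$ by Lemma~\ref{lem.base}(ii). Hence $|f|^2\le Ct$ at $r=t$, which proves the first bound. By Cauchy--Schwarz, $\sum_yP_t(x,y)|x-y|\le Ct^{-1/2}$. For the second bound, integrate $\nabla M_t=P_t$ along the segment from $a_x\one$ to $a$ and use \eqref{eq.period}.
\end{proof}

Fix $\pi=\pi_{m,a}$. In what follows, $\E$ and $\|\cdot\|_2$ refer to the joint law \eqref{eq.loc} started from $(m,a)$. Set
\[
\hat\cc_x\coloneqq\cc(w_x^{m,a}),\qquad\cE(F,F')\coloneqq\sum_x\E[\hat\cc_xD_xF\,D_xF']\,.
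\]
For $F\ge0$ with $\E F^2=1$, we write
\[
H\coloneqq\Ent F^2,\qquad\mathcal I\coloneqq\cE(F,F),\qquad u_t(a')\coloneqq\E_{\pi_{t,a'}}F,\qquad U_t\coloneqq u_t(a(t))\,.
\]

\begin{lemma}[Coarse-graining]\label{lem.coarse}
For $m\le t\le t_0$, the vector $q\coloneqq\nabla u_t(a(t))$ satisfies
\[
\|F-U_t\|_2^2\le C\mathcal I/t,\qquad\E|q|^2\le C\mathcal I,\qquad\E\langle q,-\Delta q\rangle\le Ct\mathcal I\,.
\]
\end{lemma}

\begin{proof}
The weight in Lemma~\ref{lem.base}(iii) is $\min(\pi_{t_0,a'}(h),\pi_{t_0,a'}(h+\one_x))$. Its average over $a'=a(t_0)$ is at most $\min(\pi(h),\pi(h+\one_x))$. This proves the first bound for $t=t_0$. For any $t$, the first bound implies the other two, by Lemma~\ref{lem.cov} and Cauchy--Schwarz, because $q=t\Cov(F,h\mid a(t))$. Finally, \eqref{eq.LSI} and the second bound at $t_0$ give $\|U_{t_0}-U_t\|_2^2\le C\mathcal I/t$.
\end{proof}

\begin{proposition}[From entropy to the supremum norm]\label{pro.agmon}
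If $m|\Lambda|\ge1$, then, for every $D>0$,
\[
\E\bigl[F^2\,;\,\|h-M_m(a)\|_\infty>D\bigr]\le C\sqrt{\mathcal I}+\frac CD\Bigl(\Bigl(\frac{(1+H)\mathcal I}m\Bigr)^{1/4}+\log^2|\Lambda|\Bigr)\,.
\]
\end{proposition}

\begin{proof}
Let $U\coloneqq U_{t_0}$. Since $\E|F^2-U^2|\le C\sqrt{\mathcal I}$, it suffices to bound $\E[U^2\|h-M_m\|_\infty]$. Let $r_k\coloneqq\min(2^km,t_0)$ and $N_k\coloneqq M_{r_{k+1}}-M_{r_k}$. By \eqref{eq.sde} and Lemma~\ref{lem.rows}, each coordinate of $N_k$ is a martingale increment with quadratic variation at most $C$. Hence $\E[\exp(\|N_k\|_\infty^2/C)\mid a(r_k)]\le2|\Lambda|$, and the entropy inequality gives
\[
\E\bigl[U^2\|N_k\|_\infty^2\bigr]\le C(H_k+\log|\Lambda|),\qquad H_k\coloneqq\E\Ent\bigl(U^2\mid a(r_k)\bigr)\,.
\]
We have $H_k\le C\mathcal I/r_k$ by \eqref{eq.LSI} and Lemma~\ref{lem.coarse}. Also $H_k\le\Ent U^2\le1+H$, since $U^2\le\E[F^2\mid a(t_0)]$. Taking the geometric mean and applying Cauchy--Schwarz,
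\[
\E\bigl[U^2\|N_k\|_\infty\bigr]\le C\bigl((1+H)\mathcal I/r_k\bigr)^{1/4}+C\log|\Lambda|\,.
\]
Sum over the at most $C\log|\Lambda|$ values of $k$. The remaining term $h-M_{t_0}$ has sub-Gaussian coordinates given $a(t_0)$, and contributes at most $C\log|\Lambda|$.
\end{proof}

\section{Linear response above the critical scale}\label{sec.response}

This section shows that a pinned surface in the field $\lambda$ follows springs moving at speed $\mu\lambda$. Subsection~\ref{ss.GK} constructs local correctors. Subsection~\ref{ss.replace} shows that the corrected flux acts on densities like $\mu$ times a vertical shift. Subsection~\ref{ss.entropy} inserts this in the entropy balance.

\subsection{Correctors and the mobility}\label{ss.GK}

We use the following theorem of \citet[Chapters~6 and~9]{Sheffield}. For integer heights on $\Z^2$ and an even convex potential tending to infinity, there is exactly one translation-ergodic gradient Gibbs measure with slope zero and finite specific free energy. This is the measure $\nu$. It is reversible for the generator $L$ of $\mathcal P_s$. Functions on $\Z^{\Z^2}$ below are invariant under the addition of constants.

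\begin{lemma}[Local correctors]\label{lem.corrector}
The integral \eqref{eq.GK} converges. There are bounded local functions $g_n$ such that, with
\[
G^n\coloneqq1+\sum_yD_0\tau_yg_n,\qquad\Psi^n\coloneqq-\sum_yD_0\tau_y(\dd_0+Lg_n)\,,
\]
the sequence $G^n$ is Cauchy in $L^2(\cc_0\nu)$, and
\[
\E_\nu[\cc_0G^n]\to\mu,\qquad\E_\nu[\cc_0(G^n)^2]\to\mu,\qquad\kappa_n\coloneqq\bigl|\E_\nu[\cc_0G^n\Psi^n]\bigr|\to0\,.
\]
\end{lemma}

\begin{proof}
Call a bounded function quasi-local if changing $h$ outside $[-R,R]^2$ changes it by $O(e^{-R})$. By the graphical construction, $\psi_s\coloneqq\mathcal P_s\dd_0$ is quasi-local, locally uniformly in $s$. For quasi-local functions, reversibility gives
\[
\E_\nu[\psi\,\dd_x]=-\E_\nu[\cc_xD_x\psi],\qquad\E_\nu[\psi L\psi']=-\sum_x\E_\nu[\cc_xD_x\psi\,D_x\psi']\,.
\]
So the series $\Gamma(s)\coloneqq\sum_x\E_\nu[\dd_0\mathcal P_s\dd_x]$ converges absolutely. Moreover, $\Gamma(2s)=\sum_x\E_\nu[\psi_s\tau_x\psi_s]\ge0$.

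Let $g^s\coloneqq\int_0^s\psi_{s'}\,ds'$, so that $\dd_0+Lg^s=\psi_s$, and define $G^s$ and $\Psi^s$ accordingly. The identities above and translation invariance give
\[
\E_\nu\Bigl[\cc_0G^s\sum_yD_0\tau_y\psi_{s'}\Bigr]=-\sum_y\E_\nu[\psi_{s'}\tau_y\psi_s]=-\Gamma(s+s')\,.
\]
Put $\phi(s)\coloneqq\E_\nu\cc_0-\int_0^s\Gamma$. Integrating in $s'$ yields $\E_\nu[\cc_0G^sG^{s'}]=\phi(s+s')$. Thus $\phi$ is nonnegative and decreases to $\mu$, and $G^s$ is Cauchy as $s\to\infty$. Also $\E_\nu[\cc_0G^s\Psi^s]=\Gamma(2s)$, which tends to zero along some sequence $s_n\to\infty$.

To make $g^{s_n}$ local, evaluate it on the composition of $h$ with the nearest-point projection onto $[-R,R]^2$. This changes $D_xg^{s_n}$ by $O(e^{-\max(R,|x|/2)})$. So it changes $G^{s_n}$ and $\Psi^{s_n}$ by at most $1/n$, if $R$ is large.
\end{proof}

On a large torus we set $\chi\coloneqq\sum_y\tau_yg_n$ and $X\coloneqq\sum_yh_y+\chi$. Then $D_xX=G_x\coloneqq\tau_xG^n$. Constants written $C_n$ may depend on $n$. A sequence of data $(\Lambda,m,a,F)$ is called \emph{admissible} if
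\[
m|\Lambda|\ge1,\qquad m\bigl(1+\|a\|_\infty^2+H\bigr)\to0,\qquad\mathcal I\to0\,.
\]

\begin{lemma}[Local equilibrium]\label{lem.local}
For every matrix $\mathsf B$, with $\Sigma\coloneqq\mathsf B(m-\Delta)^{-1}\mathsf B^\top$,
\begin{equation}\label{eq.quad}
\E\bigl[F^2|\mathsf B(h-M_m)|^2\bigr]\le C(\tr\Sigma+\|\Sigma\|H)\,.
\end{equation}
Along an admissible sequence, for every bounded local $\psi$,
\[
\frac1{|\Lambda|}\sum_x\E[F^2\sigma_x^2]\to0,\qquad\frac1{|\Lambda|}\sum_x\E[F^2\tau_x\psi]\to\E_\nu\psi\,.
\]
\end{lemma}

\begin{proof}
Lemma~\ref{lem.cov} holds under all tilts, so $\log\E e^{\langle f,h-M_m\rangle}\le C\langle f,(m-\Delta)^{-1}f\rangle$. Averaging over a Gaussian $f$ gives $\log\E\exp(|\mathsf B(h-M_m)|^2/(C\|\Sigma\|))\le\tr\Sigma/\|\Sigma\|$. The entropy inequality gives \eqref{eq.quad}.

Since $M_m(a)=\int_0^1P_m(\theta a)a\,d\theta$, we have $\|M_m\|_\infty\le2\|a\|_\infty$ and, by Lemma~\ref{lem.cov}, $\langle M_m,-\Delta M_m\rangle\le Cm|a|^2=o(|\Lambda|)$. The claim about $\sigma$ follows from \eqref{eq.quad} with $\mathsf B=I$. For $\mathsf B=\tau_z-I$ we have $\tr\Sigma\le|z||\Lambda|$ and $\|\Sigma\|\le|z|^2$. As $H=o(|\Lambda|)$,
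\[
\limsup\frac1{|\Lambda|}\sum_x\E\bigl[F^2(h_{x+z}-h_x)^2\bigr]\le C|z|\,.
\]
The translation-averaged laws of the gradient are therefore tight. For any limit point, almost every ergodic component has slope zero and finite mean energy, hence finite specific free energy.

Under $F^2\pi$, the net flux from $h$ to $h+\one_x$ of the pinned dynamics at zero field is $-\pi(h)\hat\cc_xD_x(F^2)$. Its total variation, averaged over $x$, is at most $C(\mathcal I/|\Lambda|)^{1/2}$. Since $\sigma\to0$, a limit point satisfies detailed balance for each single-site move. It is thus a gradient Gibbs measure, and so are its ergodic components \citep[Chapter~3]{Sheffield}. They all equal $\nu$.
\end{proof}

Since $|\hat\cc_x-\cc_x|\le C|\sigma_x|$, the lemma also applies to bounded local expressions that involve the pinned rates.

\begin{proposition}[Positivity of the mobility]\label{pro.positive}
We have $\mu>0$.
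\end{proposition}

\begin{proof}
Take $m=|\Lambda|^{-1}$. Since $X(h+1)=X(h)+|\Lambda|$, the derivative of $s\mapsto\E_{\pi_{m,s\one}}X$ equals $|\Lambda|$ at some $s\in[0,1]$. At this $s$, Proposition~\ref{pro.flow}, \eqref{eq.b} and \eqref{eq.w2} give
\[
|\Lambda|^2=\Bigl(\sum_x\E[j_xG_x]\Bigr)^2\le\sum_x\E\bigl[j_x^2/\hat\cc_x\bigr]\sum_x\E[\hat\cc_xG_x^2]\le C|\Lambda|\sum_x\E[\hat\cc_xG_x^2]\,.
\]
Lemma~\ref{lem.local} with $F=1$ gives $\E_\nu[\cc_0(G^n)^2]\ge1/C$. Let $n\to\infty$.
\end{proof}

\subsection{Replacing the corrected flux}\label{ss.replace}

Let $Y\coloneqq m\langle\one,h-M_m\rangle$ be the derivative of $\log\pi_{m,a+s}$ at $s=0$. By \eqref{eq.quad},
\begin{equation}\label{eq.Y}
\|FY\|_2^2\le Cm|\Lambda|(1+H)\,.
\end{equation}

\begin{proposition}[Flux replacement]\label{pro.replace}
There are $\eps_n\to0$ such that, for each $n$ and along every admissible sequence,
\[
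\bigl|\cE(X,F^2)-\mu\,\E[YF^2]\bigr|\le(\eps_n+o(1))\,\cN,\qquad\cN\coloneqq\sqrt{|\Lambda|\mathcal I}\,.
\]
\end{proposition}

\begin{proof}
Fix $t\in(0,t_0]$. We may assume that $m\le t^2$. Let $U\coloneqq U_t$, let $q$ be as in Lemma~\ref{lem.coarse}, and let $\tilde F\coloneqq\E[U\mid h]$. Then
\begin{equation}\label{eq.close}
\|F-\tilde F\|_2\le\|F-U\|_2\le C\sqrt{\mathcal I/t}\to0\,.
\end{equation}
Adding $\one_x$ to $h$ shifts the conditionally Gaussian vector $a(t)$ by $(1-m/t)\one_x$. Integrating along this shift gives $D_x\tilde F=\E[q_xZ_x\mid h]$. Here $Z_x$ is $1-m/t$ times an average of likelihood ratios, each of second moment at most $e^t$. So $\E[(Z_x-1)^2\mid h]\le Ct$, and Lemma~\ref{lem.coarse} gives
\begin{equation}\label{eq.tilde}
\sum_x\E(D_x\tilde F)^2\le C\mathcal I,\qquad\sum_x\E\bigl(D_x\tilde F-\E[q_x\mid h]\bigr)^2\le Ct\mathcal I\,.
\end{equation}

\emph{Step 1.} We replace $F$ by $\tilde F$. Let $-\Phi$ be the pinned generator at zero field applied to $X$, so that $\cE(X,f)=\E[\Phi f]$. The function $D_x\Phi$ is bounded by $C_n$, and it differs from $\tau_x\Psi^n$ by at most $C_n(m+\sum_{|y-x|\le C_n}|\sigma_y|)$. For $F'\in\{F,\tilde F\}$,
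\[
\|\Phi F'\|_2^2=\cE(X,\Phi F'^2)=\sum_x\E\bigl[\hat\cc_xG_x(D_x\Phi)F'^2\bigr]+\sum_x\E\bigl[\hat\cc_xG_x\Phi(h+\one_x)D_x(F'^2)\bigr]\,.
\]
The first sum is at most $(\kappa_n+o(1))|\Lambda|$, by Lemma~\ref{lem.local} and \eqref{eq.close}. The second is at most $C_n\cN(1+\|\Phi F'\|_2)$, by Cauchy--Schwarz and detailed balance. Since $\cN^2=o(|\Lambda|)$, we get $\|\Phi F'\|_2^2\le(2\kappa_n+o(1))|\Lambda|$. With \eqref{eq.close},
\begin{equation}\label{eq.step1}
\bigl|\cE(X,F^2)-\cE(X,\tilde F^2)\bigr|\le\|F-\tilde F\|_2\|\Phi(F+\tilde F)\|_2\le\bigl(C\sqrt{\kappa_n/t}+o(1)\bigr)\cN\,.
\end{equation}

\emph{Step 2.} We average the flux in space. Write $D_x(\tilde F^2)=2\tilde FD_x\tilde F+(D_x\tilde F)^2$. The last term contributes at most $C_n\mathcal I=o(\cN)$. By Lemma~\ref{lem.local}, $\sum_x\E[F^2\hat\cc_x^2G_x^2]\le C|\Lambda|$ eventually, with $C$ independent of $n$. So \eqref{eq.close} and \eqref{eq.tilde} give
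\[
\Bigl|\cE(X,\tilde F^2)-2\sum_x\E[\hat\cc_xG_xFq_x]\Bigr|\le\bigl(C\sqrt t+o(1)\bigr)\cN\,.
\]
Fix integers $k$ and $R$, and let $\mathsf A_R$ denote the average over translations in $[-R,R]^2$. In the sum $\sum_x\E[(\hat\cc_xG_x-\mu)Fq_x]$, first replace $G^n$ by $G^k$. Then replace $q$ by $\mathsf A_Rq$, using $\E|q-\mathsf A_Rq|^2\le CR^2t\mathcal I$ from Lemma~\ref{lem.coarse}, and move $\mathsf A_R$ to the other factor. Cauchy--Schwarz and Lemma~\ref{lem.local} give
\begin{equation}\label{eq.step2}
\bigl|\cE(X,\tilde F^2)-2\mu\,\E[F\langle\one,q\rangle]\bigr|\le C\bigl(e_{n,k,R}+R\sqrt t+o(1)\bigr)\cN\,,
\end{equation}
where
\[
e_{n,k,R}\coloneqq\|\cc_0(G^n-G^k)\|_{L^2(\nu)}+\|\mathsf A_R(\cc_0G^k)-\mu\|_{L^2(\nu)}\,.
\]

\emph{Step 3.} We identify the vertical shift. Differentiate $T_{m,t}(u_t^2)(a+s)$ at $s=0$, once by \eqref{eq.grad} and once directly from \eqref{eq.loc}:
\[
2\E[U\langle J_{m,t}\one,q\rangle]=\E[YU^2]+\frac{2m}t\E[U\langle\one,q\rangle]\,.
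\]
Here $\|J_{m,t}\one-\one\|_\infty\le Ct^2$ by \eqref{eq.J} and \eqref{eq.susc}, and $\|\sum_x|q_x|\|_2\le C\cN$. Moreover, $\E[U^2\mid h]$ is bounded by $\E[\E[F^2\mid a(t)]\mid h]$, a density of entropy at most $H$. So \eqref{eq.Y} holds for $U$ as well as for $F$, and \eqref{eq.close} gives $\E[Y(F^2-U^2)]=o(\cN)$. Using \eqref{eq.close} once more,
\begin{equation}\label{eq.step3}
\bigl|2\E[F\langle\one,q\rangle]-\E[YF^2]\bigr|\le\bigl(Ct^2+o(1)\bigr)\cN\,.
\end{equation}

By \eqref{eq.step1}--\eqref{eq.step3}, the proposition holds with
\[
\eps_n\coloneqq C\inf_{k,R,t}\bigl(\sqrt{\kappa_n/t}+e_{n,k,R}+R\sqrt t\bigr)\,.
\]
To see that $\eps_n\to0$, let $n\to\infty$, $t\to0$, $R\to\infty$ and $k\to\infty$ in this order, using Lemma~\ref{lem.corrector} and the ergodic theorem.
\end{proof}

\subsection{The entropy balance}\label{ss.entropy}

From now on,
\[
T\coloneqq\lambda^{-3/2},\qquad A\coloneqq\lambda T=\lambda^{-1/2}\,.
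\]

\begin{proposition}[Response of a pinned surface]\label{pro.block}
Let $(\Lambda,m,g)$ depend on $\lambda$, and suppose that, for a fixed $K$,
\[
K^{-1}\le mT\le K,\qquad1\le m|\Lambda|\le K,\qquad\|g\|_\infty\le KA\,.
\]
Let $\eta$ be the pinned dynamics with field $\lambda$ and centers $g+\mu\lambda s$, started from $\pi_{m,g}$. There are deterministic times $S\in[T,2T]$ such that, as $\lambda\downarrow0$,
\[
A^{-1}\|\eta(S)-M_m(g)-\mu\lambda S\|_\infty\to0\quad\text{in probability}\,.
\]
\end{proposition}

\begin{proof}
Let $F^2$ be the density of $\eta(s)$ with respect to $\pi=\pi_{m,g+\mu\lambda s}$, with entropy $H(s)$ and Dirichlet form $\mathcal I(s)$. The density with respect to $\pi_{m,g}$ solves a linear equation with bounded coefficients. So $\log F$ and its time derivative grow at most linearly in $h$, and we may differentiate $H$. Fix a small $\theta>0$. Choose $n$ such that $\eps_n\le\theta$ and $|\E_\nu[\cc_0G^n(G^n-1)]|\le\theta$.

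\emph{Step 1.} We differentiate the corrected entropy. The net flux from $h$ to $h+\one_x$ is
\[
\pi(h)\,\cc(w_x+\sigma_x-\lambda)\bigl(F^2-e^{-\lambda}F(h+\one_x)^2\bigr)\,.
\]
With $\alpha_x\coloneqq D_x\chi=G_x-1$ and $F_x\coloneqq e^{\lambda\alpha_x/2}F(h+\one_x)$, it follows that
\[
\frac d{ds}\bigl(H+\lambda\E[\chi F^2]\bigr)=\sum_x\E\Bigl[\cc(w_x+\sigma_x-\lambda)\bigl(F^2-e^{-\lambda G_x}F_x^2\bigr)\,2\log\frac{F_x}F\Bigr]-\mu\lambda\E[YF^2]\,.
\]
The inequality $\log z\le z-1$, used twice, gives
\[
\bigl(F^2-e^{-\lambda G_x}F_x^2\bigr)\,2\log\frac{F_x}F\le2(1-e^{-\lambda G_x})F(F_x-F)-2e^{-\lambda G_x}(F_x-F)^2\,.
\]
Substitute $F_x-F=e^{\lambda\alpha_x/2}D_xF+(e^{\lambda\alpha_x/2}-1)F$. The first term on the right equals
\[
\lambda G_xD_x(F^2)+\lambda^2G_x\alpha_xF^2\,,
\]
up to an error $C_n(\lambda(D_xF)^2+\lambda^3F^2)$. For small $\lambda$, the second term is at most $-\frac\theta3(D_xF)^2+\theta\lambda^2\alpha_x^2F^2$. Since $\cc(w_x+\sigma_x-\lambda)=(1+O(\lambda))\hat\cc_x$, we obtain
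\begin{equation}\label{eq.balance}
\begin{aligned}
\frac d{ds}\bigl(H+\lambda\E[\chi F^2]\bigr)\le{}&-\frac\theta4\mathcal I+\lambda\bigl(\cE(X,F^2)-\mu\E[YF^2]\bigr)\\
&+\lambda^2\sum_x\E\bigl[F^2\hat\cc_x(G_x\alpha_x+\theta\alpha_x^2)\bigr]+C_n\lambda^3|\Lambda|\,.
\end{aligned}
\end{equation}

\emph{Step 2.} We claim that for small $\lambda$, at every time $s\le2T$ with $H(s)\le\lambda^2|\Lambda|T$, the right side of \eqref{eq.balance} is at most
\begin{equation}\label{eq.claim}
-\tfrac\theta8\mathcal I+C\theta\lambda^2|\Lambda|\,,
\end{equation}
with $C$ independent of $\theta$. We always have $|\cE(X,F^2)|\le C_n\cN$, and \eqref{eq.Y} gives $|\E[YF^2]|\le C(K)\lambda|\Lambda|$. This proves the claim when $\mathcal I\ge C'\lambda^2|\Lambda|$, for a large $C'=C'(n,\theta,K)$.

The remaining data form admissible sequences as $\lambda\downarrow0$, because $\lambda^2|\Lambda|$ and $mA^2$ are $O(\lambda^{1/2})$. Along any such sequence, Proposition~\ref{pro.replace} eventually bounds the second term of \eqref{eq.balance} by $2\theta\lambda\cN\le\theta\mathcal I/8+8\theta\lambda^2|\Lambda|$. Lemma~\ref{lem.local} eventually bounds the third by $C\theta\lambda^2|\Lambda|$. As the sequence is arbitrary, the claim follows.

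\emph{Step 3.} We have $H(0)=0$ and $\lambda\sup|\chi|\le C_n\lambda|\Lambda|=o(\lambda^2|\Lambda|T)$. Integrating \eqref{eq.claim} shows that, if $\theta$ is small, $H$ does not reach $\lambda^2|\Lambda|T$ before time $2T$, and that
\[
\sup_{s\le2T}H(s)\le C\theta\lambda^2|\Lambda|T,\qquad\int_0^{2T}\mathcal I(s)\,ds\le C\lambda^2|\Lambda|T\,.
\]
Let $S$ minimize $\mathcal I$ on $[T,2T]$. Then $\mathcal I(S)\le C\lambda^2|\Lambda|\to0$, and $(1+H(S))\mathcal I(S)/m\le C(K)\theta A^4$. Apply Proposition~\ref{pro.agmon} and \eqref{eq.period}, and let $\theta\downarrow0$.
\end{proof}

\section{Proofs of Theorems~\ref{t.einstein} and~\ref{t.WF}}\label{sec.proofs}

Both proofs rest on the same observation. A pinned surface that stays near its centers feels a small spring force, so it can be compared with the free dynamics in a slightly different field. Theorem~\ref{t.WF} needs only one barrier on each side. For Theorem~\ref{t.einstein} we patch together copies of the process in Proposition~\ref{pro.block}.

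\begin{proof}[Proof of Theorem~\ref{t.WF}]
Fix $\lambda>0$ and $\rho\in(0,\lambda)$. For large $S$, take the torus of side $\lceil S^2\rceil$ and $m=1/S$. Let $\eta$ be the barrier with $g=0$, $\theta=\lambda-\rho$ and
\[
u\coloneqq\frac{1-e^{-\theta}}{1+C\delta}\min_{|w|\le w_*+\rho}\frac{\cc(w-\theta)}{b(w)}\,,
\]
where $C$ is the constant of Proposition~\ref{pro.flow}. By \eqref{eq.susc}, Lemma~\ref{lem.barrier} applies with $\mathsf v=2S$. So, with probability tending to one, $\|\eta(s)-us\|_\infty\le S^{3/5}$ for all $s\le S$. On this event $|\sigma_x|\le\rho$. Since $|w_x|\le w_*$, we then have $\Xi_x\le0$. The barrier thus makes no extra upward jumps, and the field acting on it is at most $\lambda$.

By comparison, $h(S)\ge\eta(S)-\lceil S^{3/5}\rceil$. Lemma~\ref{lem.speed} gives $v(\lambda)\ge u$. Let $\rho\downarrow0$, and take $\delta$ small in terms of $\eps$. For the upper bound, take $\theta=\lambda+\rho$ and define $u$ with the maximum and with $1-C\delta$. Then $\Xi_x\ge0$ on the corresponding event, and the comparison is reversed.
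\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.einstein}]
Positivity of $\mu$ is Proposition~\ref{pro.positive}. Fix a small $\eps>0$, and then let $\lambda$ be small. The constants below do not depend on $\eps$. Set
\[
m\coloneqq\eps/T,\qquad n\coloneqq\lceil\eps^{-1}m^{-1/2}\rceil\,.
\]

\emph{Step 1.} We record crude bounds. The \emph{lower barrier} has parameters $(0,0,g)$, so that $\Xi=0$. The \emph{upper barrier} has parameters $(2\lambda,B\lambda/4,g)$. By \eqref{eq.b} and Proposition~\ref{pro.flow}, we can fix a constant $B\ge\max(8,4\mu)$ for which it has $\Xi\ge0$ everywhere.

Suppose that $m^{-1}\le|\Lambda|\le4\lambda^{-14}$ and $\Lip g\le3BA/n$. Lemma~\ref{lem.rows} gives $\|M_m(g)-g\|_\infty\le C\eps A$. By Lemma~\ref{lem.cov}, Lemma~\ref{lem.barrier} applies with $\mathsf v=C\log(1/m)$. So, with probability at least $1-\lambda^{10}$,
\begin{equation}\label{eq.crude}
\text{both barriers stay within }C_1\eps A\text{ of their centers up to time }2T\,.
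\end{equation}
We assume that $C_1\eps\le1$ and $4B\eps\le1$. Their spring forces are then at most $2\eps\lambda$.

Let $h$ be the free dynamics in the field $\lambda^+\coloneqq(1+2B\eps)\lambda$, on a torus whose side is a multiple of $n$ in $[\lambda^{-7},2\lambda^{-7}]$. Tile the torus by the squares $Q_i\coloneqq ni+[0,n)^2$. In this proof, distances are taken in the supremum norm. Let $Q_i^+$ be the union of the $Q_j$ with $|j-i|\le2$. Suppose that, at some time which we call zero,
\begin{equation}\label{eq.levels}
h\ge\ell(i)\text{ on }Q_i\quad\text{and}\quad|\ell(i)-\ell(j)|\le A|i-j|\qquad\text{for all }i,j\,.
\end{equation}
On $Q_i$, the profile $g(x)\coloneqq\min_j(\ell(j)+A\operatorname{dist}(x,Q_j)/n)$ lies between $\ell(i)-A$ and $\ell(i)$. Compare $h$ with the lower barrier for this profile, lowered by $\lceil A\rceil$. With probability at least $1-\lambda^{10}$, for all $i$ and $s\le2T$,
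\begin{equation}\label{eq.floor}
h(s)\ge\ell^-(i)-BA\ \text{ on }Q_i^+,\qquad\ell^-(i)\coloneqq\min_{|j-i|\le2}\ell(j)\,.
\end{equation}

\emph{Step 2.} We build a local subsolution. Regard $Q_i^+$ as a torus of side $5n$, and put
\[
g_i(x)\coloneqq-3BA\min\bigl(1,\operatorname{dist}(x,Q_i)/n\bigr)\,.
\]
Let $\eta$ be the process of Proposition~\ref{pro.block} for this profile. We drive it by the same clocks as $h$, and sample its initial value independently. The time $S$ does not depend on $i$. By comparison, $\eta$ lies between the two barriers with profile $g_i$ and the same initial value. By \eqref{eq.crude} and Proposition~\ref{pro.block}, with probability $1-o(1)$,
\begin{equation}\label{eq.success}
\|\eta(0)-g_i\|_\infty\le C_1\eps A,\quad\sup_{s\le S}\|\eta(s)-g_i\|_\infty\le BA,\quad\|\eta(S)-g_i-\mu\lambda S\|_\infty\le C\eps A\,.
\end{equation}
Let $\xi(i)$ be the indicator that \eqref{eq.success} fails.

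Suppose that \eqref{eq.floor} and \eqref{eq.success} hold, and let $z\coloneqq\lfloor\ell^-(i)-C_1\eps A\rfloor$. Then $\eta(0)+z\le h(0)$ on $Q_i^+$. At the boundary sites of $Q_i^+$ we have $g_i=-3BA$, so $\eta(s)+z\le h(s)$ there for all $s\le S$. At the other sites, the field acting on $\eta$ is $\lambda-\sigma_x\le\lambda+2BAm=\lambda^+$. By comparison, $\eta(S)+z\le h(S)$ on $Q_i^+$. Since $g_i=0$ on $Q_i$, we conclude that on the event \eqref{eq.floor}, for every $i$,
\begin{equation}\label{eq.gain}
h(S)\ge\ell^-(i)+\mu\lambda S-C_2\eps A-2BA\,\xi(i)\quad\text{on }Q_i\,.
\end{equation}
When $\xi(i)=1$, this follows from \eqref{eq.floor} alone.

\emph{Step 3.} We iterate over the time intervals $[kS,(k+1)S]$, starting from the flat surface. Let $\xi_k$ be the corresponding indicators. Put $\ell_0\coloneqq0$ and
\[
\ell_{k+1}(i)\coloneqq\min_j\bigl(\ell_k^-(j)+\mu\lambda S-C_2\eps A-2BA\,\xi_k(j)+A|i-j|\bigr)\,.
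\]
By \eqref{eq.gain} and induction, \eqref{eq.levels} holds for $h(kS)$ and $\ell_k$ with probability at least $1-k\lambda^{10}$. The deficits $d_k(i)\coloneqq A^{-1}(k(\mu\lambda S-C_2\eps A)-\ell_k(i))$ satisfy
\[
d_{k+1}(i)=\max_j\max_{|j'-j|\le2}\bigl(d_k(j')+2B\xi_k(j)-|i-j|\bigr)\,.
\]
The variable $\xi_k(j)$ is independent of $d_k$, and $\E e^{2B\xi_k(j)/\eps}\le2$ for small $\lambda$. Bounding the maximum by a sum,
\[
\max_i\E e^{d_{k+1}(i)/\eps}\le50\sum_{j\in\Z^2}e^{-|j|}\,\max_i\E e^{d_k(i)/\eps}\,.
\]
Hence $\P(d_k(0)>C\eps k)\le e^{-k}$. Take $k=\lceil\lambda^{-3}/S\rceil$. Since $A\le\lambda S$, with probability tending to one,
\[
h_0(kS)\ge(\mu-C\eps)\lambda\,kS\,.
\]
The side of the torus exceeds $(kS)^2$, so Lemma~\ref{lem.speed} gives
\[
v\bigl((1+2B\eps)\lambda\bigr)\ge(\mu-C\eps)\lambda-C\lambda^{6/5}\,.
\]

\emph{Step 4.} For the upper bound, let $h$ have the field $(1-2B\eps)\lambda$, replace $g_i$ by $-g_i$, and reverse the inequalities in Steps~1--3. The counterpart of \eqref{eq.floor} is $h(s)\le\max_{|j-i|\le2}\ell(j)+BA$ on $Q_i^+$. It follows by comparison with the upper barrier, whose centers rise by at most $BA/2$. The field acting on $\eta$ is at least $(1-2B\eps)\lambda$, so $\eta$ is now a local supersolution. We obtain
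\[
v\bigl((1-2B\eps)\lambda\bigr)\le(\mu+C\eps)\lambda+C\lambda^{6/5}\,.
\]
Letting $\lambda\downarrow0$ and then $\eps\downarrow0$ in these two bounds completes the proof.
\end{proof}

\end{document}
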